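\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\bb}{\mathsf b}
\newcommand{\dd}{\mathsf d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Eyring--Kramers Formula in All Large Volumes]{Eyring--Kramers Formula for Zero-Field Ising and Potts Models in All Large Volumes at Low Temperatures}
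\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Metropolis dynamics of the zero-field Ising and Potts models on the periodic square and hexagonal lattices of side $L$. Kim and Seo proved that the mean transition time between two ground states is asymptotic to $\kappa_0e^{(2L+2)\beta}$ if $e^\beta\gg L^3$ (square) or $e^\beta\gg L^{10}$ (hexagonal). They conjectured that $e^\beta\gg L^{1/4}$, respectively $e^\beta\gg L^{1/3}$, suffices. We determine the mean transition time up to a factor $1+o(1)$ whenever $\beta$ and $L$ both diverge, with \emph{no relation between them}. The prefactor involves Bessel functions, and the exponent is given by the surface tension. The conjecture turns out to be false: the sharp conditions are $e^\beta\gg L$ and $e^\beta\gg L^2$. We obtain the spectral gap with the same precision. In particular, at every fixed low enough temperature the relaxation time has the exact order $L^2e^{2\mathfrak t_\beta L}$, where $\mathfrak t_\beta$ is the surface tension.
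\end{abstract}

\maketitle

\section{Introduction}

At low temperature, a Glauber dynamics stays in one ordered phase for a long time before it moves to another. An estimate of the mean waiting time that is exact up to a factor $1+o(1)$ is called an \emph{Eyring--Kramers formula}; the monographs \cite{BdH,OV} describe the general theory. This article concerns the $q$-state Potts model without external field, including the Ising case $q=2$, on a two-dimensional torus of side $L$ at inverse temperature $\beta$.

\subsubsection*{Metastability in small volumes}
Let $L$ be fixed and $\beta\to\infty$. Nardi and Zocca \cite{NZ} showed that the energy barrier between the ground states on the square lattice is $2L+2$, and derived the exponential order of the transition time. Kim and Seo \cite{KS2,KS3} described the plateau of saddle configurations and found the prefactor.

\subsubsection*{Metastability in large volumes}
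The work closest to ours is \cite{KS}, in which $L$ grows with $\beta$. Theorem 3.4 there states that the mean transition time from one ground state to another is
\begin{equation}\label{e_KS}
(\kappa_0+o(1))\,e^{(2L+2)\beta},
\end{equation}
with $\kappa_0=1/8$ on the square lattice if $e^\beta\gg L^3$, and $\kappa_0=1/12$ on the hexagonal lattice if $e^\beta\gg L^{10}$. Remark 3.5 there conjectures that these conditions can be weakened to $e^\beta\gg L^{1/4}$ and $e^\beta\gg L^{1/3}$. We know of no later improvement.

\subsubsection*{Main results}
We prove an Eyring--Kramers formula that holds as soon as $\beta\to\infty$ and $L\to\infty$, on both lattices and for all $q\ge2$ (Theorem \ref{t_EK}). It shows that, within the conjectured range, \eqref{e_KS} holds if and only if $e^\beta\gg L$ on the square lattice and $e^\beta\gg L^2$ on the hexagonal lattice (Corollary \ref{c_thr}). We also find the sharp asymptotics of the spectral gap (Theorem \ref{t_gap}), a question left open in \cite{KS}.

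\subsubsection*{Challenges in the proof}
A transition passes through a band of the new phase, bounded by two interfaces that wind around the torus. Beyond the thresholds above these interfaces carry many kinks. When $\beta$ grows slowly they also have overhangs and are surrounded by bubbles. The relevant configurations can then no longer be listed level by level.

We write an interface as a cyclic word in irreducible pieces. The upper bound on the capacity uses a locally corrected area of the band as a test function. For the lower bound we mark one kink and exchange it with each of the other pieces in turn. One round of exchanges raises the interface by one row and restores its shape exactly. This gives a flow of asymptotically optimal energy, and no information on the relaxation of the interface is needed.

\subsubsection*{Remarks on fixed temperatures and on earlier methods}
For the Ising model with free boundary conditions at a fixed low temperature, the exponential rate of the spectral gap is the surface tension \cite{Mar,CGMS}. Slow mixing of the planar Potts model at low temperatures is proved in \cite{GL}, and mixing inside one Ising phase is studied in \cite{GS,GSl,GG}. These works do not identify the polynomial prefactor of the gap.

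Several of our tools are borrowed. The static analysis is a version of the low-temperature Ornstein--Zernike theory \cite{Gal,DKS}, with the cone points of \cite{CIV}, made uniform in $\beta$. Such a decomposition, together with averaging over the bubbles, is also used for the dynamics by Ganguly and Gheissari \cite{GG}. The idea that kinks govern the mobility of a cold interface is found in \cite{Spo,KL}. The birth-and-death process of contours comes from \cite{FFG}. The count of bridges in Lemma \ref{l_band} comes from \cite{NZ,KS}.

\section{Model}

\subsection{Spin systems}
Let $\mathbb L$ be the square or the triangular lattice in the plane, with edges of length one and with one edge direction horizontal. Let $\Lambda^*=\mathbb L/L\mathbb L$. The set $\Lambda$ of faces of $\Lambda^*$ is the periodic \emph{square}, respectively \emph{hexagonal}, lattice of \cite{KS}. Two faces are neighbors if they share an edge. Fix $q\ge2$, let $\mathcal X=\mathbb Z_q^\Lambda$, and put
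\[
H(\sigma)=\sum_{y\sim y'}\mathbf 1\{\sigma(y)\ne\sigma(y')\},\qquad \mu(\sigma)=\frac1Ze^{-\beta H(\sigma)},\qquad Z=\sum_{\sigma\in\mathcal X}e^{-\beta H(\sigma)},
\]
where each pair of neighbors is counted once. The constant configuration with spin $a$ is denoted by $\mathbf a$, and $\mathcal S$ is the set of these $q$ ground states.

\subsection{Metropolis dynamics}
Write $\sigma\sim\sigma'$ if $\sigma$ and $\sigma'$ differ at exactly one face, and call the pair $\{\sigma,\sigma'\}$ a \emph{flip}. The dynamics jumps from $\sigma$ to each $\sigma'\sim\sigma$ at rate $e^{-\beta(H(\sigma')-H(\sigma))^+}$. We write $\mathbb E_\sigma$ for its expectation and $\tau_{\mathcal A}$ for hitting times. Its Dirichlet form and spectral gap are
\[
D(f)=\sum_{\text{flips }\{\sigma,\sigma'\}}\min\{\mu(\sigma),\mu(\sigma')\}\,[f(\sigma)-f(\sigma')]^2,\qquad \gap=\inf_f\frac{D(f)}{\Var_\mu f}.
\]

\begin{notation}
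The two lattices are treated together by means of the following constants.
\[
\begin{array}{l|cccccc}
 & |\Lambda| & \text{degree }\dd & \text{directions }\mathsf n & \kappa_0=1/(4\mathsf n) & z & \bb\\ \hline
\text{square} & L^2&4&2&1/8&e^{-\beta}&0\\
\text{hexagonal} & 2L^2&3&3&1/12&e^{-\beta/2}&1
\end{array}
\]
Here $z$ will be the weight of a kink and $\bb$ the energy needed to move it. In both cases $z^2e^{-\bb\beta}=e^{-2\beta}$. We put
\[
x=Lz,\qquad \lambda=(q-1)|\Lambda|e^{-\dd\beta},
\]
so that $\lambda$ is the total jump rate out of a ground state.

Throughout, $\min\{\beta,L\}$ is large, and $o(1)$ denotes a quantity that tends to zero as $\min\{\beta,L\}\to\infty$, uniformly in all variables except $q$. The positive constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $q$ and may change from line to line.
\end{notation}

\section{Main Results}

\subsection{Surface tension}
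Fix a horizontal closed line of $\Lambda^*$. For each of its $L$ edges, with the face $y$ above and $y'$ below, replace the corresponding term of $H$ by $\mathbf 1\{\sigma(y)+1\ne\sigma(y')\}$. Let $Z^{\rm tw}$ be the resulting partition function.

\begin{prop}\label{p_tension}
For large $\beta$, the surface tension $\mathfrak t_\beta=-\lim_{L\to\infty}L^{-1}\log(Z^{\rm tw}/Z)$ exists, and $\mathfrak t_\beta=\beta-2z+O(z^2)$.
\end{prop}

For the Ising model on the square lattice, this agrees with Onsager's expression $\beta+\log\tanh(\beta/2)$, which we do not use.

\subsection{Eyring--Kramers formula}
Let $I_m$ be the modified Bessel functions, and put
\[
J_m(t)=e^{-2t}I_m(2t)=\int_{-\pi}^{\pi}e^{-2t(1-\cos\theta)}e^{-im\theta}\,\frac{d\theta}{2\pi}.
\]
For $t>0$ we have the standard bounds
\begin{equation}\label{e_J}
J_0(t)\asymp(1+t)^{-1/2},\quad J_1(t)\asymp\min\{t,1\}J_0(t),\quad |J_m|\le J_0,\quad |J_m'|\le4J_0 .
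\end{equation}
Define two time scales by
\begin{equation}\label{e_T}
T=\kappa_0\,\frac{x}{J_0(x)J_1(x)}\,e^{2\mathfrak t_\beta L+2\beta},\qquad T^*=\frac Z\lambda .
\end{equation}

\begin{thm}[Eyring--Kramers formula]\label{t_EK}
On both lattices, for all $q\ge2$ and all distinct $\mathbf a,\mathbf b\in\mathcal S$,
\[
\mathbb E_{\mathbf a}[\tau_{\mathbf b}]=(q-1)\,\mathbb E_{\mathbf a}[\tau_{\mathcal S\setminus\{\mathbf a\}}]=(1+o(1))\,(T+T^*)\qquad\text{as }\min\{\beta,L\}\to\infty .
\]
\end{thm}

\begin{rem}\label{r_scales}
The term $T$ is the time needed to change phase, and $T^*$ is the time needed to find the exact ground state. By \eqref{e_J},
\begin{equation}\label{e_Tcrude}
c\,e^{2(\beta-1)L+2\beta}\le T\le CL^2e^{(2L+2)\beta}.
\end{equation}
Also $\log Z=(1+o(1))\lambda+O(1)$, by \eqref{e_mu} and \eqref{e_Xit} below. Hence $T^*$ is negligible if $\lambda\le(2-c)\beta L$, and dominant if $\lambda\ge(2+c)\beta L$.
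\end{rem}

Let $\Psi(t)=t/(I_0(2t)I_1(2t))$. The power series of $I_0$ and $I_1$ show that $\Psi$ decreases strictly from $\Psi(0)=1$ to $\Psi(\infty)=0$.

\begin{cor}[Sharp threshold]\label{c_thr}
Let $L\to\infty$, with $e^\beta\gg L^{1/4}$ on the square lattice and $e^\beta\gg L^{1/3}$ on the hexagonal lattice. If $x\to x_0\in[0,\infty]$, then
\[
e^{-(2L+2)\beta}\,\mathbb E_{\mathbf a}[\tau_{\mathbf b}]\longrightarrow\kappa_0\Psi(x_0).
\]
In this range, \eqref{e_KS} therefore holds if and only if $e^\beta\gg L$ on the square lattice and $e^\beta\gg L^2$ on the hexagonal lattice. The conjecture in \cite[Remark 3.5]{KS} is false.
\end{cor}

\begin{proof}
Here $\lambda=o(L)$, so $T^*=o(T)$. By Proposition \ref{p_tension}, $T=\kappa_0e^{(2L+2)\beta}\Psi(x)e^{O(xz)}$. This settles the case $x_0<\infty$. For $x_0=\infty$, use $\Psi(x)\le C(1+x)^2e^{-4x}$. The equivalence follows by passing to subsequences.
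\end{proof}

\subsection{Spectral gap}

\begin{thm}\label{t_gap}
On both lattices and for all $q\ge2$, we have $\gap=(q+o(1))/T$ as $\min\{\beta,L\}\to\infty$.
\end{thm}

The error is uniform, and $J_0(t)J_1(t)\sim1/(4\pi t)$ as $t\to\infty$. This gives a statement at fixed temperature.

\begin{cor}
For each $\varepsilon>0$ there is $\beta_0$ such that, for each fixed $\beta\ge\beta_0$ and all large $L$, the relaxation time $1/\gap$ lies within a factor $1\pm\varepsilon$ of
\[
\frac{\pi}{2q}\,L^2e^{2\mathfrak t_\beta L}\quad\text{(square)},\qquad \frac{\pi e^\beta}{3q}\,L^2e^{2\mathfrak t_\beta L}\quad\text{(hexagonal)}.
\]
\end{cor}

\begin{rem}
We do not prove that $L^2e^{2\mathfrak t_\beta L}\gap$ converges for fixed $\beta$, and the method does not reach temperatures close to the critical one.
\end{rem}

\subsection{Outline of the article}
Sections \ref{s_cont} and \ref{s_int} contain the equilibrium estimates. Section \ref{s_strat} reduces the theorems to four propositions on the Dirichlet form. These are proved in Sections \ref{s_ub}, \ref{s_phase} and \ref{s_lb}.

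\section{Preliminaries on Contours}\label{s_cont}

\subsection{Chains and skeletons}
A \emph{chain} on $\mathbb L$ or $\Lambda^*$ is a finitely supported antisymmetric $\mathbb Z_q$-valued function $\alpha$ on oriented edges. Let $|\alpha|$ be the number of edges in its support, and $V(\alpha)$ the set of their endpoints. Length is subadditive. It does not increase when a planar chain is projected to the torus by summing over lifts.

A \emph{cycle} is a chain with zero divergence, and a \emph{contour} is a cycle with non-empty connected support. Each cycle is a sum of vertex-disjoint contours in a unique way. A contour $\eta$ has $|V(\eta)|\le|\eta|$ and $|\eta|\ge\dd$, and $|\eta|=\dd$ only if it surrounds a single face. At most $C^n$ connected chains of length $n$ contain a given vertex.

For a function $u$ on faces, let $\partial u(e)$ be its value to the left of $e$ minus its value to the right. Then $H(\sigma)=|\partial\sigma|$, and we write $V(\sigma)=V(\partial\sigma)$. Each planar cycle equals $\partial u$ for a unique finitely supported $u$, which vanishes outside the convex hull of the cycle.

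Put
\[
\delta=\min\{\beta,L\}^{-1/4},\qquad \epsilon=e^{-2\beta}.
\]
We often use that $C^Le^{C\beta}e^{-c\beta\delta L}=o(1)$. A contour $\eta$ on the torus is \emph{small} if $|\eta|<\delta L$, and \emph{large} otherwise. A small contour lifts to the plane, and this defines $u_\eta$ with $\partial u_\eta=\eta$.

The letter $\omega$ denotes a family of vertex-disjoint small contours. We write $\#\omega$ for their number, $\|\omega\|$ for their total length, and $u_\omega=\sum_{\eta\in\omega}u_\eta$. Every configuration has a unique representation
\[
\sigma=\xi+u_\omega,
\]
in which $\partial\xi$ has only large contours and $\omega$ avoids $V(\xi)$. We call $\xi$ the \emph{skeleton} of $\sigma$. The \emph{phase} $\cW_a$ is the set of configurations with skeleton $\mathbf a$.

For a set $V$ of vertices, let $\Xi(V)=\sum e^{-\beta\|\omega\|}$, summed over the families that avoid $V$. Let $\nu_V$ be the corresponding probability measure. Put
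\[
\Xi=\Xi(\emptyset),\qquad\nu=\nu_\emptyset,\qquad p(V)=\Xi(V)/\Xi,\qquad W(\alpha)=e^{-\beta|\alpha|}p(V(\alpha)).
\]
Note that $\nu_V(\eta\in\omega)\le e^{-\beta|\eta|}$. A cycle of length $n$ has at most $nL^{-3/4}$ large contours, so
\begin{equation}\label{e_count}
\text{at most $C^n$ cycles of length $n$ have only large contours.}
\end{equation}
Hence $\sum e^{-\beta H(\xi)}=o(1)$, where the sum is over the non-constant skeletons. It follows that
\begin{equation}\label{e_mu}
Z=(q+o(1))\,\Xi,\qquad \mu(\xi+u_\omega)=\frac{W(\partial\xi)\,\nu_{V(\xi)}(\omega)}{q+o(1)}.
\end{equation}

Finally, let $\Xi_t=\sum_\omega t^{\#\omega}e^{-\beta\|\omega\|}$ for $0\le t\le1$. The derivative of $\log\Xi_t$ is $\sum_\eta e^{-\beta|\eta|}p_t(\eta)$. Here $p_t(\eta)\ge1-\epsilon|\eta|$ is the probability that the corresponding random family avoids $V(\eta)$. Therefore
\begin{equation}\label{e_Xit}
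\frac d{dt}\log\Xi_t=(1+o(1))\lambda .
\end{equation}

\subsection{Cluster expansion}
Every contour has at least three edges, so $\sum_{\eta\ni v}e^{(1-3\beta/4)|\eta|}\le\epsilon$ for each vertex $v$. This verifies the condition of Koteck\'y and Preiss \cite{KP} for the functions $\epsilon|V(\eta)|$ and $\beta|\eta|/4$. Their theorem gives
\begin{equation}\label{e_KP}
\log p(V)=-\sum_{\cC\text{ meets }V}\Phi(\cC),\qquad \sum_{\cC\ni v}|\Phi(\cC)|\,e^{\beta|\cC|/4}\le\epsilon .
\end{equation}
Here a \emph{cluster} $\cC$ is a finite set of small contours with connected union, and $|\cC|$ is their total length. The number $\Phi(\cC)$ depends only on the lengths of these contours and on which pairs intersect. In particular,
\begin{equation}\label{e_dens}
\nu_{V'}\le e^{\epsilon|V'\setminus V|}\,\nu_V\qquad\text{for }V\subseteq V'.
\end{equation}
For a finite set $V$ in the plane we define $p(V)$ by \eqref{e_KP}, using all planar contours. The same bound on $\Phi$ holds there.

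\begin{lem}\label{l_FKG}
For all sets $V,V'$ of vertices of $\Lambda^*$, we have $p(V)p(V')\le(1+o(1))\,p(V\cup V')$.
\end{lem}

\begin{proof}
For a set $E$ of edges, let $\mu[E]$ be the probability that $\partial\sigma$ vanishes on $E$. If $E$ is the set of edges that meet $V$, the argument for \eqref{e_mu} gives $\mu[E]=(1+o(1))p(V)$.

Declare each edge with $\partial\sigma=0$ open, independently with probability $1-e^{-\beta}$. The open edges follow the random-cluster measure, which is positively associated \cite[Theorems 1.13 and 3.8]{Gri}. All edges of $E$ are open with probability $(1-e^{-\beta})^{|E|}\mu[E]$. Hence $\mu[E\cup E']\ge\mu[E]\,\mu[E'\setminus E]\ge\mu[E]\,\mu[E']$.
\end{proof}

\subsection{Two inequalities for small contours}
For a function $h$ of $\omega$, put $\nabla_\eta h(\omega)=\mathbf 1\{\eta\in\omega\}\,[h(\omega)-h(\omega\setminus\{\eta\})]$. Let $d$ be the graph distance.

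\begin{lem}\label{l_gas}
For every $h$, $V$ and $v$,
\begin{align}
|\nu_V(h)-\nu_{V\cup\{v\}}(h)|&\le2\sum_\eta e^{-d(v,\eta)}\,\nu_V(|\nabla_\eta h|),\label{e_trans}\\
\Var_\nu h&\le2\sum_\eta\nu\big((\nabla_\eta h)^2\big).\label{e_Poin}
\end{align}
\end{lem}

\begin{proof}
We prove \eqref{e_trans} by downward induction on $V$. It is trivial if $v\in V$. Otherwise, conditioning on the contour through $v$ gives
\[
\nu_V(h)-\nu_{V\cup\{v\}}(h)=\sum_{\eta\ni v}\nu_V(\nabla_\eta h)+\sum_{\eta\ni v}\nu_V(\eta\in\omega)\big[\nu_{V\cup V(\eta)}(h)-\nu_{V\cup\{v\}}(h)\big].
\]
Let $\Sigma$ be the right-hand side of \eqref{e_trans}. The first sum is at most $\Sigma/2$ in absolute value. In the bracket, add the vertices of $\eta$ one at a time. The induction hypothesis and \eqref{e_dens} bound the bracket by $|\eta|e^{2|\eta|}\Sigma$. Since $\sum_{\eta\ni v}|\eta|e^{(2-\beta)|\eta|}\le1/2$, the induction is complete.

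For \eqref{e_Poin}, let each contour die at rate one. Let $\eta$ be born at rate $e^{-\beta|\eta|}$ when it avoids the contours present. This chain is reversible for $\nu$, with Dirichlet form $\sum_\eta\nu((\nabla_\eta h)^2)$. Run two copies with the same clocks, and let $\varrho$ be the total length of the contours present in exactly one copy. Deaths decrease $\varrho$ at mean rate $\varrho$. Births increase it at mean rate at most $\varrho\sum_{\eta\ni v}|\eta|e^{-\beta|\eta|}\le\varrho/2$. So the semigroup contracts the Lipschitz seminorm by $e^{-t/2}$. Applied to an eigenfunction, this shows that the spectral gap is at least $1/2$.
\end{proof}

\section{Structure of Interfaces}\label{s_int}

\subsection{Arcs and pieces}
Let $\cY=\{(r_1,r_2)\in\mathbb R^2:|r_2|\le6r_1\}$, and fix a \emph{label} $s\in\mathbb Z_q\setminus\{0\}$.

\begin{defn}
Let $r$ and $r'$ be distinct midpoints of horizontal edges of $\mathbb L$. An \emph{arc} $A$ from $r$ to $r'$ consists of a chain, the half-edge to the right of $r$, and the half-edge to the left of $r'$. Both half-edges carry $s$ to the right. We require that the divergence vanish at all vertices, and that the support be connected and contained in $(r+\cY)\cap(r'-\cY)$.

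A \emph{break point} is a midpoint $r''$ of a horizontal edge of the support such that the support lies in $(r''+\cY)\cup(r''-\cY)$. A \emph{piece} is an arc with no break point other than its ends.
\end{defn}

Half-edges have length $1/2$. The displacement of $A$ is $\mathbf v(A)=(X(A),Y(A))$, where $X\ge1$ is the horizontal distance and $Y\in\mathbb Z$ is counted in rows. The \emph{excess} of $A$ is $\ex(A)=|A|-X(A)$. At most $2\ex(A)$ edges of $A$ are not horizontal.

Since $\cY$ is a convex cone, cutting at the break points identifies arcs, up to translation, with finite words in the pieces. An arc extended by two half-lines is the boundary of a coloring of the plane. Permuting the colors shows that the sums below do not depend on $s$.

A loop contributes at least $2$ to the excess. Hence
\begin{equation}\label{e_simple}
\text{an arc of excess less than $2$ is a simple path.}
\end{equation}
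The only piece of excess zero is the \emph{flat} piece $F$, made of two half-edges. Next come the two \emph{kinks} $K^\pm$, with $Y=\pm1$. They have a single edge between the half-edges, vertical on the square lattice and slanted forward on the triangular one. We have $e^{-\beta\ex(K^\pm)}=z$, and $e^{-\beta\ex(P)}\le z^2$ for all other non-flat pieces $P$.

A horizontal \emph{interface} is the projection to $\Lambda^*$ of an arc with displacement $(L,0)$ and excess less than $\delta L$. It is a contour, and it spans at most $2\delta L$ rows. Its break points are those of its periodic lift, and they cut it into a cyclic word. Interfaces in the other $\mathsf n-1$ directions are obtained by rotation.

\begin{lem}\label{l_piece}
\textup{(1)} Every piece $P\ne F$ satisfies $|P|\le C_0\ex(P)$, for an absolute constant $C_0$.

\textup{(2)} A contour of length less than $(1+\delta)L$ that contains a non-contractible loop is an interface.
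\end{lem}

\begin{proof}
Let $A$ be an arc. Project its length measure to the horizontal axis, and subtract Lebesgue measure on the image. The result is a non-negative measure $m$ of mass $\ex(A)$.

Suppose that the midpoint $r$ of a horizontal edge is not a break point. Then some point $r'$ of $A$ satisfies $3t:=|r_2'-r_2|>6|r_1'-r_1|$, and necessarily $t\ge c$. Put $J=[r_1-t,r_1+t]$, and join $r$ to $r'$ by a simple path in $A$. If the path stays above $J$, then $m(J)\ge3t-2t$. Otherwise it covers a subinterval of length $t/2$ twice. In both cases $m(J)\ge|J|/4$.

By the Vitali covering lemma, the union of these intervals has measure at most $12\ex(A)$. The part of $A$ above the union therefore has length at most $13\ex(A)$. Each horizontal edge without a break point contributes at least $c$ to this length. Thus
\[
|A|\le1+\#\{\text{interior break points}\}+C\ex(A).
\]
This proves (1), because $\ex(P)\ge1/2$ for $P\ne F$.

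In (2), the loop is too short to do anything but wind once along an edge direction, say the horizontal one. The contour then spans at most $2\delta L$ rows and has a periodic lift. The same argument on the circle $\mathbb R/L\mathbb Z$ gives at least $L-C\delta L>0$ break points. Cutting at one of them gives the required arc.
\end{proof}

\subsection{Local limit theorem}
For an arc $A$, put $w(A)=e^{-\beta\ex(A)}p(V(A))$, where $V(A)$ is its set of lattice vertices. A cluster that meets $r-\cY$ and contains $v\in r+\cY$ has $|\cC|\ge|v-r|/7$. By \eqref{e_KP},
\begin{equation}\label{e_cone}
\sum_{\cC\text{ meets }r-\cY\text{ and }r+\cY}|\Phi(\cC)|\,e^{\beta|\cC|/8}\le C\epsilon .
\end{equation}
Consequently, uniformly over all arcs,
\begin{equation}\label{e_cut}
w(AA')=e^{O(\epsilon)}w(A)w(A').
\end{equation}
If the interface $\gamma$ is the projection of $A$, then also
\begin{equation}\label{e_close}
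W(\gamma)=(1+o(1))\,e^{-\beta L}w(A).
\end{equation}
Indeed, the clusters with $|\cC|\ge\delta L$ contribute $o(1)$ to $\log p$, both on the torus and in the plane. The remaining clusters correspond to each other by projection, except for those that meet both $A$ and $A+(L,0)$. These are controlled by \eqref{e_cone}.

Let $G(n,m)$ be the sum of $w(A)$ over the words with displacement $(n,m)$. The empty word has weight one.

\begin{prop}\label{p_LLT}
There is $g=g_\beta=2z+O(z^2)$ such that, for all lattice vectors $(n,m)$ with $n\ge0$,
\[
G(n,m)=e^{gn}\big[J_m(nz)+O(z)J_0(nz)\big].
\]
\end{prop}

\begin{proof}
For a word $P_1\cdots P_k$ and $i<j$, let $U_{ij}$ be the sum of $\Phi(\cC)$ over the clusters that meet $P_i$ and $P_j$ but no piece between them. It depends only on $P_i\cdots P_j$, and
\[
w(P_1\cdots P_k)=\prod_iw(P_i)\prod_{i<j}e^{U_{ij}},\qquad |U_{ij}|\le C\epsilon e^{-\beta(j-i)/8},
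\]
the bound coming from \eqref{e_cone}. Expand $\prod(1+(e^{U_{ij}}-1))$, and cut the word at every junction covered by no chosen interval $[i,j]$. This gives
\[
\sum_{n,m}G(n,m)t^{2n}e^{im\theta}=\frac1{1-B(t,\theta)},\qquad B(t,\theta)=\sum_{A\neq\emptyset}\widehat w(A)\,t^{2X(A)}e^{i\theta Y(A)}
\]
for small $|t|$. Here $\widehat w(P_1\cdots P_k)$ is $\prod_iw(P_i)$ times the sum of $\prod(e^{U_{ij}}-1)$ over the families of intervals that cover all $k-1$ junctions. For $k\ge2$, the modulus of this last sum is at most
\[
C\epsilon e^{-\beta(k-1)/16}\prod_{i<j}\big(1+e^{-\beta(j-i)/16}\big)\le C\epsilon\,(2e^{-\beta/16})^{k-1}.
\]
Together with Lemma \ref{l_piece}(1) and $\epsilon\le z^2$, this shows that $B$ is analytic, and that
\begin{equation}\label{e_B}
B(t,\theta)=t^2+2z\,t^{2X(K^+)}\cos\theta+O(z^2)\qquad\text{for }|t|\le2,\ |\operatorname{Im}\theta|\le1 .
\end{equation}
By reflection, $B$ is even in $\theta$.

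By Rouch\'e's theorem, $1-B(\cdot,\theta)$ has exactly two zeros in $|t|<2$, one near $1$ and one near $-1$. Write the first as $e^{-g(\theta)/2}$. Then $g(\theta)-2z\cos\theta$ is even, analytic and $O(z^2)$ in the strip. With $g=g(0)$, Cauchy's estimates give
\[
g(\theta)=g-2z(1-\cos\theta)(1+O(z))\qquad\text{for }\theta\in[-\pi,\pi].
\]

We extract $G(n,m)$ by integrating over $\theta$ and over a small circle in $t$, and then move the circle to $|t|=2$. There $(1-B)^{-1}=(1-t^2)^{-1}+O(z)$, and the first term integrates to zero. So the large circle contributes $O(z4^{-n})$. At both zeros, $t\,\partial_tB=2+O(z)$.

For a lattice vector $(X,Y)$, the number $2X$ is even on the square lattice and has the parity of $Y$ on the triangular one. The integrand is therefore invariant under $(t,\theta)\mapsto(-t,\theta)$, respectively $(-t,\theta+\pi)$, and the two zeros contribute equally. Hence
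\[
G(n,m)=\int_{-\pi}^\pi(1+O(z))\,e^{ng(\theta)}e^{-im\theta}\,\frac{d\theta}{2\pi}+O(z4^{-n}).
\]
With $\kappa=nz(1-\cos\theta)$ we have $e^{n(g(\theta)-g)}=e^{-2\kappa}+O(z)e^{-\kappa}$. Since $J_0(nz/2)\le CJ_0(nz)$, the proposition follows.
\end{proof}

\subsection{Counting of interfaces}
Put
\[
\cZ=Le^{-(\beta-g)L}J_0(x),\qquad \rho=J_1(x)/J_0(x),\qquad \cK=Lz\rho\,\cZ .
\]
By \eqref{e_J},
\begin{equation}\label{e_rho}
z/\rho\asymp\max\{1/L,\,z\}=o(1).
\end{equation}
For a word $A$ with $X(A)\le L$, let $N_A(\gamma)$ be the number of break points of $\gamma$ at which an occurrence of $A$ begins.

\begin{prop}\label{p_count}
The following hold, with sums over the interfaces of a given direction and label.
\begin{enumerate}
\item For every word $A$ with $X(A)\le L$, \ $\sum_\gamma W(\gamma)N_A(\gamma)\le CL\cZ\,e^{|A|-\beta\ex(A)}$.
\item For each fixed piece $P$ with $Y(P)=\pm1$, \ $\sum_\gamma W(\gamma)N_P(\gamma)=(1+o(1))L\rho\cZ\,e^{-\beta\ex(P)}$. For $P=K^\pm$ this equals $(1+o(1))\cK$.
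\item $\sum_\gamma W(\gamma)=(1+o(1))\cZ$.
\end{enumerate}
\end{prop}

\begin{proof}
An interface with a chosen break point is specified by one of $L^2$ positions and a word. The words of displacement $(L,0)$ and excess at least $\delta L$ have total weight at most $C^Le^{-\beta\delta L/2}$. By \eqref{e_cut} and \eqref{e_close},
\[
\sum_\gamma W(\gamma)N_A(\gamma)=(1+o(1))L^2e^{-\beta L}\big[w(A)\,G\big((L,0)-\mathbf v(A)\big)-E_A\big]
\]
with $0\le E_A\le C^Le^{-\beta\delta L/2}$. Now apply Proposition \ref{p_LLT}, \eqref{e_J} and \eqref{e_rho}. This gives (2). It also gives (1), because $J_0(x-t)\le e^{4t}J_0(x)$. For $A=F$ the sum equals $(1+o(1))L\cZ$. Finally, (3) follows from $\sum_PX(P)N_P=L$, since by (1) the non-flat pieces contribute $O(zL\cZ)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p_tension}]
Let $\gamma_0$ be the straight horizontal interface with label $1$. Then $Z^{\rm tw}=\sum_\sigma e^{-\beta|\partial\sigma+\gamma_0|}=q\,\Xi\sum_\alpha W(\alpha)$, where $\alpha$ runs over the cycles homologous to $\gamma_0$ that have only large contours. By Lemma \ref{l_piece}(2), those shorter than $(1+\delta)L$ are exactly the horizontal interfaces with label $1$. The others contribute $o(\cZ)$ by \eqref{e_count}. Hence $Z^{\rm tw}/Z=(1+o(1))\cZ$. Fixing a large $\beta$ and letting $L\to\infty$ gives $\mathfrak t_\beta=\beta-g$.
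\end{proof}

Since $\mathfrak t_\beta=\beta-g$, definition \eqref{e_T} can be rewritten as
\begin{equation}\label{e_TZK}
\frac1T=\frac{4\mathsf n\,e^{-\bb\beta}\cZ\cK}{L^4}.
\end{equation}

\section{General Strategy}\label{s_strat}

For $f:\mathcal X\to\mathbb R$ and a skeleton $\xi$, put
\[
\bar f(\xi)=\sum_\omega\nu_{V(\xi)}(\omega)f(\xi+u_\omega),\qquad \bar f_a=\bar f(\mathbf a)=\mu(f\mid\cW_a).
\]
Write $D=D_\circ+\sum_aD_a$, where $D_a$ is the contribution of the flips that contain $\mathbf a$. Sums over $\{a,b\}$ run over unordered pairs of distinct spins.

\begin{prop}\label{p_ub}
For all real numbers $(t_a)$ there is a function $f$, equal to $t_a$ on each $\cW_a$, such that
\[
D(f)\le\frac{1+o(1)}{qT}\sum_{\{a,b\}}(t_a-t_b)^2 .
\]
\end{prop}

\begin{prop}\label{p_lb}
For every $f$,
\[
\frac1{qT}\sum_{\{a,b\}}(\bar f_a-\bar f_b)^2\le D_\circ(f)+o(1)D(f).
\]
\end{prop}

\begin{prop}\label{p_ground}
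For every $f$ and $a$,
\[
|f(\mathbf a)-\bar f_a|\le\sqrt{T^*D_a(f)}+o(1)\sqrt{(T+T^*)D(f)} .
\]
\end{prop}

\begin{prop}\label{p_var}
For every $f$,
\[
\Var_\mu f\le\frac{1+o(1)}{q^2}\sum_{\{a,b\}}(\bar f_a-\bar f_b)^2+o(T)D(f).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t_EK}]
By symmetry and the strong Markov property,
\[
\mathbb E_{\mathbf a}[\tau_{\mathbf b}]=\mathbb E_{\mathbf a}[\tau_{\mathcal S\setminus\{\mathbf a\}}]+\frac{q-2}{q-1}\,\mathbb E_{\mathbf a}[\tau_{\mathbf b}],
\]
which is the first equality. The commute time between two states is the reciprocal of their capacity, and the capacity is given by the Dirichlet principle \cite[Chapter 7]{BdH}. By symmetry,
\begin{equation}\label{e_var}
\mathbb E_{\mathbf a}[\tau_{\mathbf b}]=\sup_f\frac{[f(\mathbf a)-f(\mathbf b)]^2}{2D(f)}.
\end{equation}

Take the function of Proposition \ref{p_ub} with $t_a=T$, $t_b=-T$ and all other values zero. It has $D(f)\le(2+o(1))T$. Change its values at $\mathbf a$ and $\mathbf b$ to $\pm(T+T^*)$. The flips containing a ground state have total weight $\lambda/Z=1/T^*$, so the change adds $2T^*$ to $D(f)$. Thus \eqref{e_var} is at least $(1-o(1))(T+T^*)$.

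Conversely, $(\bar f_a-\bar f_b)^2\le\frac2q\sum_{\{a',b'\}}(\bar f_{a'}-\bar f_{b'})^2$ for every $f$. Propositions \ref{p_lb} and \ref{p_ground} give
\[
|f(\mathbf a)-f(\mathbf b)|\le\sqrt{T^*D_a(f)}+\sqrt{2TD_\circ(f)}+\sqrt{T^*D_b(f)}+o(1)\sqrt{(T+T^*)D(f)} .
\]
By the Cauchy--Schwarz inequality, this is at most $(1+o(1))\sqrt{2(T+T^*)D(f)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_gap}]
Propositions \ref{p_lb} and \ref{p_var} give $\Var_\mu f\le(1+o(1))TD(f)/q$. Since $\mu(\cW_a)=1/q-o(1)$, the function of Proposition \ref{p_ub} has variance at least $(1-o(1))q^{-2}\sum_{\{a,b\}}(t_a-t_b)^2$. This gives the matching bound.
\end{proof}

\section{Upper Bound for Capacities}\label{s_ub}

In this section we prove Proposition \ref{p_ub}.

\subsection{Construction of the test function}
A \emph{strip} is a closed row of faces in one of the $\mathsf n$ directions. A \emph{bridge} of $\xi$ is a strip on which $\xi$ is constant. A \emph{band} is a skeleton whose boundary consists of two disjoint parallel interfaces. Its two \emph{colors} are the spins that the interfaces separate. Call a skeleton \emph{regular} if $H(\xi)<(2+\delta)L$.

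\begin{lem}\label{l_band}
A regular skeleton has at least $(1-\delta)L$ bridges. If they do not all have the same spin, then the skeleton is a band.
\end{lem}

\begin{proof}
A strip that is not a bridge contains at least two edges of $\partial\xi$ in its interior. Each edge is interior to $\mathsf n-1$ strips. So there are at least $\mathsf nL-(\mathsf n-1)H(\xi)/2\ge(1-\delta)L$ bridges.

Two bridges with different spins are parallel. Each of the two annuli between them contains a non-contractible loop of $\partial\xi$. No contour crosses a bridge, so these loops belong to different contours. Each of them has length at least $L$, hence less than $(1+\delta)L$, and there is no room for a third large contour. Now apply Lemma \ref{l_piece}(2).
\end{proof}

On the square lattice put $\tilde\xi=\xi$. On the hexagonal lattice, let $\tilde\xi(y)$ be the spin shared by at least two neighbors of $y$ if there is one, and $\xi(y)$ otherwise. Order the spins arbitrarily. For a band with colors $a<b$, let $m(\xi)$ be the fraction of faces at which $\tilde\xi=b$. The number of bridges of spin $b$ is then $(m(\xi)+O(\delta))L$.

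Let $\varphi$ be $0$ on $[0,\sqrt\delta]$, $1$ on $[1-\sqrt\delta,1]$, and linear in between. If $\sigma$ has a regular skeleton $\xi$, put
\[
f(\sigma)=\begin{cases}t_a&\text{if all bridges of $\xi$ have spin }a,\\ t_a+(t_b-t_a)\,\varphi(m(\xi))&\text{if $\xi$ has bridges of spins }a<b.\end{cases}
\]
For all other $\sigma$, put $f(\sigma)=t_0$.

\subsection{Computation of the Dirichlet form}
By \eqref{e_count}, irregular skeletons have probability at most $C^Le^{-(2+\delta)\beta L}$. By \eqref{e_Tcrude}, the flips that involve them contribute $o(1/T)\max(t_a-t_b)^2$.

Consider a flip $\{\sigma,\sigma'\}$ at a face $y$, with regular skeletons $\xi,\xi'$ and $f(\sigma)\ne f(\sigma')$. Contours that contain no vertex of $y$ are unaffected by the flip. Let $\ell$ be the largest length of a small contour of $\sigma$ or $\sigma'$ that touches $y$, with $\ell=0$ if there is none. Then $\xi'-\xi$ vanishes beyond distance $\ell+1$ from $y$. So at most $C\delta L$ strips are affected.

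If fewer than $\frac34\sqrt\delta L$ bridges have a spin other than $a$, then $f=t_a$. It follows that $\xi$ and $\xi'$ are bands with the same direction and the same colors $a,b$, and with at least $\frac12\sqrt\delta L$ bridges of each color. The face $y$ touches exactly one interface $\gamma$ of $\xi$, and the other interface $\gamma'$ is unchanged. The two are far apart, so by \eqref{e_KP} and \eqref{e_mu} the skeleton $\xi$ has probability $(1+o(1))W(\gamma)W(\gamma')/q$.

Put $\Delta=L^2(m(\xi')-m(\xi))$. Then $|\Delta|\le C(1+\ell)^2$, and
\[
[f(\sigma)-f(\sigma')]^2\le(1+o(1))(t_a-t_b)^2\Delta^2/L^4 .
\]
There are $\mathsf n$ directions and two choices of the side of the band on which $\gamma$ lies. The sum over $\gamma'$ is at most $(1+o(1))\cZ$. By \eqref{e_TZK}, it suffices to bound the remaining sum of $W(\gamma)\Delta^2$, over $\gamma$ and the flips and averaged over $\omega$, by
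\begin{equation}\label{e_goal}
(2+o(1))\,e^{-\bb\beta}\cK .
\end{equation}
Since $e^{-\bb\beta}\cK=L\cZ e^{-2\beta}\rho/z$, terms of order $L\cZ e^{-2\beta}$ are negligible by \eqref{e_rho}.

\medskip\noindent\textbf{(Case 1: $\ell>0$)} Charge the flip to an endpoint that has a small contour of length $\ell$ touching $y$. There are $O(L)$ choices of $y$. The contribution is at most $CL\cZ\sum_{\ell\ge3}\ell^4C^\ell e^{-\beta\ell}$, which is negligible.

\medskip
From now on $\ell=0$. Then $\xi'$ is obtained from $\xi$ by the same flip, with the same change of energy. We charge the flip to its endpoint of higher energy, and half to each endpoint in case of a tie. So we may assume $H(\xi')\le H(\xi)$, which forces at least two sides of $y$ to lie on $\gamma$. Let $A$ be the subword of $\gamma$ formed by the pieces that come within horizontal distance $3$ of the center of $y$. It has at most $8$ pieces.

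\medskip\noindent\textbf{(Case 2: $\ell=0$ and $\ex(A)\ge2$)} By Lemma \ref{l_piece}, $|A|\le8+C_0\ex(A)$. By Proposition \ref{p_count}(1), the contribution is at most
\[
CL\cZ\sum_A|A|\,e^{|A|-\beta\ex(A)}=O(L\cZ e^{-2\beta}).
\]

\medskip\noindent\textbf{(Case 3: $\ell=0$ and $\ex(A)<2$)} By \eqref{e_simple}, $A$ is a simple path separating $a$ from $b$. A flip to a third spin would raise the energy.

On the square lattice, $A$ has exactly one vertical edge. It belongs to a kink, and $y$ is one of the two faces adjacent to it. Both flips preserve the energy and have $|\Delta|=1$. The total for $\gamma$ is at most $N_{K^+}(\gamma)+N_{K^-}(\gamma)$, and Proposition \ref{p_count}(2) gives \eqref{e_goal}.

On the hexagonal lattice, name the steps of $A$ by compass directions. A step E has excess $0$, the steps NE and SE have $1/2$, the steps NW and SW have $3/2$, and W has $2$. Call a triangle with two sides on the path a \emph{tip}. Near $y$, the function $\tilde\xi$ differs from $\xi$ exactly at the tips. The face $y$ is a tip, and flipping it lowers the energy and leaves $\tilde\xi(y)$ unchanged.

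The two steps along $y$ are, in some order, NE and SE, or E and NW, or E and SW. As $\ex(A)\le3/2$, the flip creates no new tip. It destroys a second tip only if $y$ lies on one of the four pieces whose full steps are
\[
\text{(NE,\,SE,\,NE)},\quad\text{(SE,\,NE,\,SE)},\quad\text{(E,\,NW,\,E)},\quad\text{(E,\,SW,\,E)}.
\]
In all other cases $\Delta=0$. Each of the four pieces has excess $3/2$, has $Y=\pm1$, and offers two flips with $|\Delta|=1/2$. By Proposition \ref{p_count}(2), the total is at most
\[
(1+o(1))\cdot4\cdot2\cdot\tfrac14\cdot L\rho\cZ e^{-3\beta/2}=(2+o(1))e^{-\beta}\cK .
\]
This proves \eqref{e_goal}, and hence Proposition \ref{p_ub}.\qed

\section{Relaxation inside a Phase}\label{s_phase}

\subsection{Paths of low energy}
Choose a basis $e_1,e_2$ of unit vectors of $\mathbb L$, at an angle of $90^\circ$ on the square lattice and $120^\circ$ on the triangular one. In these coordinates a unit \emph{cell} is either a square, or two triangles separated by the diagonal from its lower left to its upper right corner. A \emph{move} adds to a chain a multiple of the boundary of one face.

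Suppose that a planar chain has zero divergence at $v$. Suppose also that all its edges at $v$ belong to one cell, of which $v$ is the lower left or the upper right corner. We can then \emph{clear} $v$, that is, remove it from the support.
\begin{itemize}
\item On the square lattice, one move cancels both edges at $v$ and alters two others.
\item On the triangular lattice, cancel each occupied side of the cell at $v$ by a move at the triangle that contains it. This alters the diagonal and one other side. At the end the diagonal is empty, since the divergence at $v$ is zero.
\end{itemize}
In both cases the final length is at most the initial one, and the intermediate length exceeds the initial one by at most $\bb$.

Let the chain lie in a coordinate rectangle, with zero divergence on the left column. This column can be cleared from bottom to top. Its last vertex is then automatically empty, because it has only one edge left. In the same way one clears the bottom row from left to right, the right column from top to bottom, and the top row from right to left.

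\begin{lem}\label{l_flat}
Let $\alpha,\alpha'$ be planar chains with the same divergence, vanishing outside two vertices $v,v'$. Suppose that $|\alpha'|\le|\alpha|$, and that $v$, $v'$ and both supports lie in a set of diameter $\ell$. Then $\alpha$ can be turned into $\alpha'$ by at most $C\ell^2$ moves, through chains of length at most $|\alpha|+\bb$.
\end{lem}

\begin{proof}
Choose the basis so that $v$ is the upper left and $v'$ the lower right corner of a possibly degenerate rectangle $Q$. Clear outer rows and columns until the chain lies in $Q$. Then clear the vertices of $Q$ outside its left column and bottom row, row by row from the top and from right to left in each row. The resulting chain is supported on a fixed simple path, so it is determined by its divergence. Do the same with $\alpha'$, and reverse this second sequence of moves.
\end{proof}

For $u:\Lambda\to\mathbb Z_q$, let $u^v$ be its translate by the vertex $v$. Fix $u,u'$ that differ at one face, and fix $h\in\mathbb R$. The map $(\sigma,v)\mapsto(\sigma+u^v,\sigma+u'^v)$ is injective. Therefore
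\begin{equation}\label{e_step}
\sum_{(\sigma,v):\ H(\sigma+u^v),\,H(\sigma+u'^v)\le H(\sigma)+h}\mu(\sigma)\,[f(\sigma+u^v)-f(\sigma+u'^v)]^2\le2e^{\beta h}D(f).
\end{equation}
Apply this along the path of Lemma \ref{l_flat} from a small contour $\eta$ to $0$. By subadditivity of the length, the other contours cannot raise the barrier. We get
\begin{equation}\label{e_remove}
\sum_v\ \sum_{\sigma\text{ having the contour }\eta^v}\mu(\sigma)\,[f(\sigma)-f(\sigma-u_\eta^v)]^2\le C|\eta|^4e^{\bb\beta}D(f).
\end{equation}
If $|\eta|\le4$, the factor $e^{\bb\beta}$ can be omitted. Indeed, on the triangular lattice $\eta$ is then a triangle or a rhombus, and it can be removed with decreasing length.

A \emph{shape} is a small contour up to translation. Summing \eqref{e_remove} over the shapes, and using \eqref{e_Poin} and \eqref{e_mu}, gives
\begin{equation}\label{e_PoinW}
\Var_\mu(f\mid\cW_a)\le C^Le^\beta D(f).
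\end{equation}
By \eqref{e_Tcrude}, $C^Le^\beta=o(T)$ for every constant $C$.

\subsection{Proof of Proposition \ref{p_ground}}
If $\lambda\le L$, then $\Xi\le C^L$ by \eqref{e_Xit}. Hence $|f(\mathbf a)-\bar f_a|^2\le\Xi\Var_\mu(f\mid\cW_a)=o(T)D(f)$.

Suppose now that $\lambda>L$. Sample a family from $\nu$, give its contours independent uniform marks in $[0,1]$, and delete them in decreasing order of the marks. Let $\phi(\omega,\eta)$ be the probability that this process passes from $\omega$ to $\omega\setminus\{\eta\}$. With $h(\omega)=f(\mathbf a+u_\omega)$,
\begin{equation}\label{e_thin}
\bar f_a-f(\mathbf a)=\sum_{\omega,\eta}\phi(\omega,\eta)\,\nabla_\eta h(\omega).
\end{equation}
If $\#\omega=k$ and $\eta\in\omega$, conditioning on the mark of $\eta$ gives
\[
\phi(\omega,\eta)=\int_0^1t^{k-1}\sum_{\omega'\supseteq\omega}\nu(\omega')(1-t)^{\#\omega'-k}\,dt\le Z\mu(\mathbf a+u_\omega)\,m_k,\qquad m_k=\int_0^1t^{k-1}\frac{\Xi_{1-t}}{\Xi}\,dt .
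\]
By \eqref{e_Xit}, $\Xi_{1-t}/\Xi\le e^{-(1-o(1))\lambda t}$. Hence
\[
m_1\le\frac{1+o(1)}\lambda,\qquad\sum_{k=2}^{L^2}m_k\le\frac C{\lambda^2}+L^2e^{-\lambda/3}=o(1/\lambda).
\]

Fix a shape of length $n$. Consider the event that the process passes from $k$ contours to $k-1$ by deleting a contour of this shape. By exchangeability its probability is largest for $k=1$. It is therefore at most $L^2e^{-\beta n}m_1\le Ce^{-\beta(n-\dd)}$.

We split \eqref{e_thin} into three parts and apply the Cauchy--Schwarz inequality to each.
\begin{itemize}
\item The terms with $k=1$ and $n=\dd$ give at most $\sqrt{Zm_1D_a(f)}\le(1+o(1))\sqrt{T^*D_a(f)}$.
\item The terms with $k\ge2$ and $n=\dd$ give at most $\big(Z\sum_{k\ge2}m_k\,D(f)\big)^{1/2}=o(1)\sqrt{T^*D(f)}$.
\item By \eqref{e_remove}, a shape of length $n>\dd$ gives at most
\[
Cn^2\Big(e^{-\beta(n-\dd)}\,e^{\bb\beta\mathbf 1\{n\ge5\}}\,T^*D(f)\Big)^{1/2}.
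\]
The sum over these shapes is $O(e^{-\beta/2})\sqrt{T^*D(f)}$.
\end{itemize}
This proves the proposition.\qed

\subsection{Proof of Proposition \ref{p_var}}
Let $\cW=\bigcup_a\cW_a$. For $\sigma=\xi+u_\omega\notin\cW$, we repaint some faces of $\xi$ one at a time and keep $u_\omega$ unchanged. The result $\Theta\sigma$ will have three properties:
\begin{enumerate}
\item $H(\Theta\sigma)\le H(\sigma)-\delta L$;
\item the energy along the way is at most $H(\sigma)+(2-1/q)L+3$;
\item the sequence of functions added to $\sigma$ belongs to a fixed list of at most $C^L$ sequences.
\end{enumerate}

Suppose first that $H(\xi)\le10^5L$. Fix a horizontal line, and let $a$ be the most frequent spin of $\xi$ among the $L$ faces just below its edges. Paint all faces with $a$, row by row upward from the line and consecutively within each row. At any time, new disagreements occur on at most $(1-1/q)L$ edges of the line and on at most $L+3$ edges of the advancing front. This gives (2). Property (1) holds because $H(\xi)\ge\delta L$, and (3) follows from \eqref{e_count}.

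Suppose next that $H(\xi)>10^5L$. By averaging, some closed box of $\lfloor L/100\rfloor^2$ cells contains at least $L$ edges of $\partial\xi$. Shrink its side one unit at a time to get a box $Q$ that contains between $L$ and $2L$ such edges. Paint $Q$ with spin $0$, row by row. The boundary of the painted set always has at most $L/10$ edges, which gives (1) and (2). The edges of $\partial\xi$ in $Q$, together with the boundary of $Q$, form a graph with at most $3L$ edges and at most $1+2/\delta$ components. This gives (3).

Subtract a constant from $f$ so that $\sum_a\bar f_a=0$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. By (2), (3), \eqref{e_step} and \eqref{e_Tcrude},
\[
\|(f-f\circ\Theta)\mathbf 1_{\cW^c}\|^2\le C^Le^{\beta((2-1/q)L+3)}D(f)=o(T)D(f).
\]
By (1) and (3), $\|(f\circ\Theta)\mathbf 1_{\cW^c}\|^2\le C^Le^{-\beta\delta L}\|f\|^2=o(1)\|f\|^2$. Together with \eqref{e_PoinW}, this gives
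\[
\|f\|^2\le\frac1q\sum_a\bar f_a^{\,2}+o(T)D(f)+o(1)\|f\|^2 .
\]
Since $\sum_a\bar f_a^{\,2}=q^{-1}\sum_{\{a,b\}}(\bar f_a-\bar f_b)^2$, the proposition follows.\qed

\section{Lower Bound for Capacities}\label{s_lb}

It remains to prove Proposition \ref{p_lb}. For each of the $\mathsf n$ directions, fix a rotation that makes it horizontal. A \emph{channel} $\mathfrak c$ consists of an ordered pair $(a,b)$ of distinct spins, a direction, and a kink type $K\in\{K^+,K^-\}$. We shall construct pairwise disjoint sets $\mathcal E_{\mathfrak c}$ of flips, none containing a ground state, such that
\begin{equation}\label{e_channel}
|\bar f_a-\bar f_b|\le\sqrt{4\mathsf nqT}\,\Big(\sqrt{D_{\mathfrak c}(f)}+o(1)\sqrt{D(f)}\Big).
\end{equation}
Here $D_{\mathfrak c}$ is the contribution of $\mathcal E_{\mathfrak c}$ to $D$. Each unordered pair $\{a,b\}$ has $4\mathsf n$ channels. So Proposition \ref{p_lb} follows by squaring \eqref{e_channel} and summing over the channels.

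We describe the horizontal channel with $K=K^+$. The one with $K=K^-$ is its mirror image under a left-right reflection.

\subsection{Construction of the flow}
A \emph{marked pair} $\chi$ consists of an interface $\gamma_1$ with label $b-a$, an interface $\gamma_2$ with label $a-b$, and one occurrence of $K$ in $\gamma_2$, called the mark. Let $v(\chi)$ be the first vertex of the mark, and put $W(\chi)=W(\gamma_1)W(\gamma_2)$.

We call $\chi$ \emph{disjoint} if $\gamma_1$ and $\gamma_2$ share no vertex. It then defines a band $\xi_\chi$, with color $b$ above $\gamma_1$ and below $\gamma_2$, and color $a$ on the other side. By Lemma \ref{l_FKG} and \eqref{e_mu}, however close the interfaces are,
\begin{equation}\label{e_dom}
W(\chi)\,\nu_{V(\xi_\chi)}(\omega)\le(q+o(1))\,\mu(\xi_\chi+u_\omega).
\end{equation}
Moreover, $(\xi_\chi+u_\omega,\,v(\chi))$ determines $(\chi,\omega)$. These two facts allow us to apply \eqref{e_step} and \eqref{e_remove} to sums over $(\chi,\omega)$.

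Let $P$ be the piece that precedes the mark. Define $S\chi$ by replacing $PK$ with $KP$ and leaving everything else in place. This translates $P$ by $\mathbf v(K)$, hence one row up. The map $S$ is a permutation of the marked pairs.

If $\gamma_2$ has $n\le L$ unmarked pieces, then $S^n$ translates $\gamma_2$ and its mark by $\mathbf v(K)$, and $S^{nL}\chi=\chi$. Also $w(KAA')=e^{O(\epsilon)}w(KA'A)$ by \eqref{e_cut}. With \eqref{e_close}, we conclude:
\begin{equation}\label{e_orbit}
\begin{gathered}
\text{each orbit of $S$ has between $L$ and $L^2$ elements,}\\
\text{and $W$ is constant on it up to a factor $1+o(1)$.}
\end{gathered}
\end{equation}

Put $c_0=\min\{1/100,\,1/(2C_0)\}$ and $R=2+2\beta^{-1}\log L$. Note that $C^R=L^{o(1)}$ for every constant $C$. Call $\chi$ \emph{good} if
\begin{equation}\label{e_good}
\ex(A)\le c_0|A|+R
\end{equation}
for every subword $A$ of the cyclic word $\gamma_1$, and of the cyclic word $\gamma_2$ with the mark deleted. Goodness is invariant under $S$. By Lemma \ref{l_piece}, all pieces of a good pair have length at most $CR$.

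Let $M$ be the total weight of the good pairs. Let $M_P$ be the weight of those in which $P$ precedes the mark.

\begin{lem}\label{l_M}
We have $M=(1+o(1))\cZ\cK$. For every constant $C$, we have $\sum_{P\ne F}C^{|P|}\sqrt{M_P}=o(\sqrt M)$.
\end{lem}

\begin{proof}
By Proposition \ref{p_count}, all marked pairs together weigh $(1+o(1))\cZ\cK$. Those in which a word $A$ immediately precedes the mark weigh at most
\begin{equation}\label{e_AK}
C\cZ\cdot L\cZ z\,e^{|A|-\beta\ex(A)}=C\rho^{-1}e^{|A|-\beta\ex(A)}\cZ\cK .
\end{equation}
If $A$ occurs anywhere in $\gamma_2$ with the mark deleted, then it precedes the mark after fewer than $L$ applications of $S$. By \eqref{e_orbit}, such pairs weigh at most $CL$ times \eqref{e_AK}. The same bound holds for occurrences in $\gamma_1$, by Proposition \ref{p_count}(1).

The sum of $e^{|A|-\beta\ex(A)}$ over the words that violate \eqref{e_good} is at most $Ce^{-\beta R}$. Since $\rho\ge ce^{-\beta}$, we have $L\rho^{-1}e^{-\beta R}=o(1)$. This proves the first claim. By \eqref{e_AK} and Lemma \ref{l_piece}(1), the sum in the second claim is $O(\sqrt{Mz/\rho})$, and \eqref{e_rho} applies.
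\end{proof}

\subsection{Cost of one exchange}
Let $\mathcal G_P$ be the set of good $\chi$ such that $P$ precedes the mark and both $\chi$ and $S\chi$ are disjoint.

Let $\chi\in\mathcal G_F$, and let $\omega$ avoid $V(\xi_\chi)\cup V(\xi_{S\chi})$. Put $\sigma=\xi_\chi+u_\omega$ and $\sigma'=\xi_{S\chi}+u_\omega$. These configurations have the same energy. On the square lattice they form one flip. On the hexagonal lattice they differ on two triangles. They are then joined by two paths of two flips each, whose middle configurations have energy $H(\sigma)+1$. In both cases,
\begin{equation}\label{e_rhomb}
\mu(\sigma)[f(\sigma)-f(\sigma')]^2\le e^{\bb\beta}\times\big(\text{contribution of these flips to }D(f)\big).
\end{equation}
On the hexagonal lattice, this follows by averaging the inequality $(s+t)^2\le2s^2+2t^2$ over the two paths. Let $\mathcal E_{\mathfrak c}$ be the set of all these flips.

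Each such flip determines the channel, $\chi$ and $\omega$. To see this, take an endpoint of least energy. Its skeleton is a band, which gives the direction, the colors and $\omega$. The flipped face has a side on exactly one interface, which must be $\gamma_2$. Either the non-horizontal edge of the mark is such a side, or the only such side is a horizontal edge between that edge and another horizontal edge. This identifies the mark and its type. Finally, the endpoint is $\sigma$ if the face lies above $\gamma_2$, and $\sigma'$ if it lies below. In particular, the sets $\mathcal E_{\mathfrak c}$ are pairwise disjoint.

\begin{lem}\label{l_swap}
Put $\mathcal N_P=\big(\sum_{\chi\in\mathcal G_P}W(\chi)[\bar f(\xi_{S\chi})-\bar f(\xi_\chi)]^2\big)^{1/2}$. Then
\[
\mathcal N_P\le C^{|P|}\sqrt{e^{\bb\beta}D(f)},\qquad \mathcal N_F\le\sqrt{qe^{\bb\beta}}\,\Big(\sqrt{D_{\mathfrak c}(f)}+o(1)\sqrt{D(f)}\Big).
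\]
\end{lem}

\begin{proof}
Write $V=V(\xi_\chi)$, $V'=V(\xi_{S\chi})$, $h(\omega)=f(\xi_\chi+u_\omega)$ and $h'(\omega)=f(\xi_{S\chi}+u_\omega)$. Then
\[
\bar f(\xi_{S\chi})-\bar f(\xi_\chi)=\nu_{V\cup V'}(h'-h)+[\nu_{V\cup V'}(h)-\nu_V(h)]+[\nu_{V'}(h')-\nu_{V\cup V'}(h')].
\]
We bound the three terms in $\ell^2(\mathcal G_P,W)$.

For the first term, use Jensen's inequality, \eqref{e_dens} and \eqref{e_dom}. If $P=F$, then \eqref{e_rhomb} bounds its norm by $\sqrt{(q+o(1))e^{\bb\beta}D_{\mathfrak c}(f)}$. For general $P$, apply Lemma \ref{l_flat} to $PK$ and $KP$ without their outer half-edges. This gives a sequence of at most $C|P|^2$ moves that depends only on $P$. Translated to $v(\chi)$, it leads from $\xi_\chi+u_\omega$ to $\xi_{S\chi}+u_\omega$, and it raises the energy by at most $\bb$. By \eqref{e_step}, the norm is at most $C^{|P|}\sqrt{e^{\bb\beta}D(f)}$.

For the second term, add the vertices of $V'\setminus V$ one at a time. There are at most $|P|+2$ of them, all within distance $|P|+2$ of $v(\chi)$. By \eqref{e_trans}, \eqref{e_dens} and the Cauchy--Schwarz inequality,
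\[
|\nu_{V\cup V'}(h)-\nu_V(h)|\le C^{|P|}\sum_\eta e^{-d(0,\eta)}e^{-\beta|\eta|/2}\,\nu_V\big((\nabla_{\eta^{v(\chi)}}h)^2\big)^{1/2}.
\]
By Minkowski's inequality, \eqref{e_dom} and \eqref{e_remove}, the norm of this term is at most
\[
C^{|P|}\sum_\eta e^{-d(0,\eta)}e^{-\beta|\eta|/2}|\eta|^2\sqrt{e^{\bb\beta}D(f)}\le C^{|P|}e^{-3\beta/2}\sqrt{e^{\bb\beta}D(f)} .
\]
The third term obeys the same bound, because $W(\chi)\le2W(S\chi)$.
\end{proof}

\subsection{Closing the band}
Each good orbit contains a pair in which $\gamma_2$ lies $L/2+O(\delta L)$ rows above $\gamma_1$. Choose one. Let $\chi_-,\dots,\chi_+$ be the maximal run of consecutive disjoint pairs that contains it.

The run does end in both directions. Indeed, $\gamma_2$ travels around the torus, and it cannot jump over $\gamma_1$, because two consecutive positions share a vertex. Thus $S\chi_+$ and $S^{-1}\chi_-$ are not disjoint. Since $S$ moves pieces only upward, $\xi_{\chi_+}$ equals $b$ and $\xi_{\chi_-}$ equals $a$, outside $O(\delta L)$ rows around $\gamma_1$.

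Let $\mathcal G_\pm$ be the set of the pairs $\chi_\pm$, one from each good orbit. For $\chi\in\mathcal G_+$, put $\tilde f(\chi)=\sum_\omega\nu_{V(\xi_\chi)}(\omega)f(\mathbf b+u_\omega)$. For $\chi\in\mathcal G_-$, use $\mathbf a$ in place of $\mathbf b$. Since $\nu_{V(\xi_\chi)}\le C^L\nu$, inequality \eqref{e_PoinW} gives
\begin{equation}\label{e_refill}
|\tilde f(\chi_+)-\bar f_b|+|\tilde f(\chi_-)-\bar f_a|\le o(1)\sqrt{TD(f)} .
\end{equation}

\begin{lem}\label{l_close}
We have
\[
\mathcal N_\pm:=\Big(\sum_{\chi\in\mathcal G_\pm}W(\chi)[\bar f(\xi_\chi)-\tilde f(\chi)]^2\Big)^{1/2}\le C^R\sqrt{e^{\bb\beta}D(f)} .
\]
\end{lem}

\begin{proof}
We treat $\mathcal G_+$. For $\mathcal G_-$, replace $S$ by $S^{-1}$ and $b$ by $a$. We construct a path from $\xi_\chi$ to $\mathbf b$ that does not depend on $\omega$, and then add $u_\omega$ to it. All choices are made by fixed translation-invariant rules.

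\medskip\noindent\textbf{(Step 1: contact)} Perform the exchange $S$ by the moves of Lemma \ref{l_flat}. The new interface $\gamma_2'$ shares a vertex $v_*$ with $\gamma_1$. All common vertices lie in the two exchanged pieces.

\medskip\noindent\textbf{(Step 2: cutting)} Let $P$ be the piece of $\gamma_1$ that contains $v_*$, and identify its two ends. The resulting graph is connected and carries a nowhere vanishing chain of zero divergence. So no single edge disconnects it. By Menger's theorem, $P$ contains edge-disjoint paths from $v_*$ to its two ends. By Lemma \ref{l_flat}, we can replace $P$ with these two paths, carrying the label from left to right. Do the same for $\gamma_2'$.

Each interface can now be cut at $v_*$ and lifted to a connected planar \emph{strand} from $v_*$ to $v_*+(L,0)$. The labels are opposite, so the sum of the two strands is a planar cycle $\Gamma$. Its length is at most $H(\xi_\chi)$, and it projects to the boundary of the current configuration. Only $O(R)$ edges can cancel in the sum.

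\medskip\noindent\textbf{(Step 3: sweeping)} Take $e_1$ horizontal, and number the columns so that $v_*$ lies in column $0$. Clear the columns of $\Gamma$ from left to right, and project the moves to the torus. The final configuration is constant. It equals $\mathbf b$, since only $O(\delta L)$ rows around $\gamma_1$ have changed. In all three steps the energy stays at most $H(\xi_\chi)+\bb$.

\medskip
We next show that the energy falls linearly during the sweep. For $k\ge0$, let $\Gamma_k$ be the part of $\Gamma$ on the edges that meet a column of index less than $k$.

By \eqref{e_good}, an initial subword $A$ of a strand has $\ex(A)\le X(A)/99+2R$. So it spans at most $X(A)/49+4R$ rows, and it ends in a column of index at least $X(A)/2-CR$. Hence $\Gamma_k$ is determined by initial parts of the strands with $X\le2k+CR$. Together these have at most $C(k+R)$ edges and span at most $k/4+CR$ rows. On the other hand, $|\Gamma_k|\ge k-CR$ as long as the sweep lasts, because the strands are connected.

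When the columns below $k$ have been cleared, $\Gamma_k$ has been replaced by the chain on column $k$ with the same divergence. This chain has length at most $k/4+CR$.

Let stage $0$ consist of Steps 1 and 2 and the clearing of the negative columns. For $k\ge1$, let stage $k$ be the clearing of column $k-1$. After adding $u_\omega$, the energy during stage $k$ is at most
\[
H(\xi_\chi+u_\omega)+\bb-(k/2-CR)^+ .
\]
Stage $k$ has at most $C(k+R)^2$ moves. Relative to $v(\chi)$, all moves up to the end of this stage are determined by $v_*$, the pieces involved in Steps 1 and 2, and the initial parts of the strands described above. There are at most $C^{k+R}$ possibilities for these data.

Apply \eqref{e_step} to each move of each possibility. By Jensen's and Minkowski's inequalities and \eqref{e_dom},
\[
\mathcal N_+\le\sum_{k\ge0}C^{k+R}e^{-\beta(k/2-CR)^+/2}\sqrt{e^{\bb\beta}D(f)} .
\]
For large $\beta$, the series is at most $C^R$, with a larger constant $C$.
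\end{proof}

\subsection{Proof of Proposition \ref{p_lb}}
In each good orbit, telescope $\bar f(\xi_\chi)$ along the run from $\chi_-$ to $\chi_+$. By \eqref{e_refill},
\[
|\bar f_a-\bar f_b|\le o(1)\sqrt{TD(f)}+\sum_{\chi=\chi_-}^{S^{-1}\chi_+}|\bar f(\xi_{S\chi})-\bar f(\xi_\chi)|+\sum_{\chi=\chi_\pm}|\bar f(\xi_\chi)-\tilde f(\chi)| .
\]
Multiply this by the total weight of the orbit. By \eqref{e_orbit}, that weight is at most $(1+o(1))L^2W(\chi)$ for each $\chi$ in the orbit. Also by \eqref{e_orbit}, each of $\mathcal G_+$ and $\mathcal G_-$ weighs at most $2M/L$. Sum over the orbits and use the Cauchy--Schwarz inequality:
\[
M|\bar f_a-\bar f_b|\le o(1)M\sqrt{TD(f)}+(1+o(1))L^2\Big[\sum_P\sqrt{M_P}\,\mathcal N_P+\sqrt{2M/L}\,(\mathcal N_++\mathcal N_-)\Big].
\]
We have $M_F\le M$ and $C^R=o(\sqrt L)$. By Lemmas \ref{l_M}, \ref{l_swap} and \ref{l_close}, the bracket is at most
\[
\sqrt{Mqe^{\bb\beta}}\,\Big(\sqrt{D_{\mathfrak c}(f)}+o(1)\sqrt{D(f)}\Big).
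\]
Finally, $L^4e^{\bb\beta}/M=(4\mathsf n+o(1))T$ by Lemma \ref{l_M} and \eqref{e_TZK}. This proves \eqref{e_channel} and Proposition \ref{p_lb}. The proofs of Theorems \ref{t_EK} and \ref{t_gap} are now complete.\qed

\end{document}
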